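# Cohomological Hall algebras and attractor invariants of all toric Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the localized equivariant cohomological Hall algebra of every consistent brane tiling embeds in the shuffle algebra and is generated by its components of simple dimension vector. It is therefore the positive half of the reduced quiver Yangian. This covers every affine toric Calabi–Yau threefold, including those whose crepant resolutions have compact divisors. As a step in the proof we establish, for every consistent tiling, the conjectured vanishing of attractor invariants away from the simple dimension vectors and the kernel of the skew Euler form.

## 1. Results

### 1.1. Setting

A *brane tiling* is a finite quiver $Q$ embedded in a real 2-torus $\mathbb T$ whose complement is a union of discs, called faces, each bounded by an oriented cycle of length at least 3. Faces are positive or negative according to their orientation, and each arrow occurs once in a face of each sign. The potential $W$ is the signed sum of the faces, and $J=\mathbb CQ/(\partial_aW)$.

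The tiling is *consistent* if there is $R:Q_1\to\mathbb R_{>0}$ with
$$\sum_{a\in F}R_a=2,\qquad \sum_{s(a)=i}(1-R_a)+\sum_{t(a)=i}(1-R_a)=2 \tag{1}$$
for all faces $F$ and vertices $i$. This is equivalent to the other standard consistency conditions [Bo]. The tiling is *geometrically consistent* if one can take all $R_a<1$. Every Gorenstein affine toric threefold comes from a geometrically consistent tiling [Br, Theorem 8.6].

Let a torus $T$ scale each arrow $a$ with weight $-h_a$. We assume that the $h_a$ sum to zero around each face, and that the induced map $H_1(\mathbb T,\mathbb Z)\to X^*(T)$ is injective. The basic example is the 2-torus preserving the Calabi–Yau form. Cohomology has rational coefficients, and $\mathbb K=\operatorname{Frac}H_T(\mathrm{pt})$.

Let $\mathcal H=\bigoplus_d\mathcal H_d$ be the $T$-equivariant cohomological Hall algebra (CoHA) of $(Q,W)$, defined in [KS] and recalled in §2. It has a homomorphism $\iota$ to the shuffle algebra
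$$\mathcal V=\bigoplus_d H_T(\mathrm{pt})[z_{i,1},\dots,z_{i,d_i}]^{\rm sym}_{i\in Q_0},$$
whose product has kernel
$$\zeta_{ij}(z,w)=\frac{\prod_{a:i\to j}(w-z-h_a)}{(w-z)^{\delta_{ij}}}.$$
Write $e_i$ for the simple dimension vectors. Let $\mathcal Y^+\subset\mathcal V_{\mathbb K}$ be the $\mathbb K$-subalgebra generated by the $\mathcal V_{e_i}$. Up to sign conventions, this is the positive half of the quiver Yangian of [LY] modulo the kernel of its shuffle realization. That quotient is the *reduced* algebra, in the sense of [N2].

### 1.2. Main theorems

**Theorem A.** *Let $(Q,W)$ be a consistent brane tiling.*

1. *The map $\iota:\mathcal H_{\mathbb K}\to\mathcal V_{\mathbb K}$ is injective.*
2. *Its image is $\mathcal Y^+$. In particular $\mathcal H_{\mathbb K}$ is generated by the $\mathcal H_{e_i}$.*
3. *Suppose the tiling is geometrically consistent. Then the image consists exactly of the polynomials satisfying the wheel conditions: for each face $i_0\xrightarrow{a_1}i_1\to\cdots\xrightarrow{a_k}i_k=i_0$, they vanish when distinct variables $z^{(j)}$ of colours $i_j$, $j\in\mathbb Z/k$, satisfy $z^{(j)}=z^{(j-1)}+h_{a_j}$.*

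For a real linear form $\theta$ on dimension vectors, a module $M$ is *$\theta$-semistable* if $\theta(M)=0$ and $\theta(M')\le0$ for all submodules $M'$. The *self-stability* of $d$ is the form
$$\theta_d(e)=\sum_{a\in Q_1}\big(d_{s(a)}e_{t(a)}-e_{s(a)}d_{t(a)}\big).$$
The attractor invariant $\Omega_*(d)$ is the refined Donaldson–Thomas invariant for a small generic perturbation of $\theta_d$ in $d^\perp$. It does not depend on the perturbation [MP].

**Theorem B.** *Let $(Q,W)$ be a consistent brane tiling, and let $d$ be a dimension vector with $\theta_d\ne0$. Then one of the following holds.*

- *$d$ is a multiple of $e_i$ for a vertex $i$ without loops.*
- *Every neighbourhood of $\theta_d$ in $d^\perp$ contains a nonempty open set of $\theta$ for which there is no $\theta$-semistable $J$-module of dimension $d$.*

*Consequently $\Omega_*(d)=0$ unless $d=e_i$ for some $i$, or $\theta_d=0$.*

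### 1.3. Previous results

The comparison of these CoHAs with Yangians was proposed in [LY, RSYZ]. For $\mathbb C^3$ and $\mathbb C\times\mathbb C^2/\mathbb Z_n$ the CoHA is preprojective and has been identified with half of an affine Yangian; see [D1, Ji].

Cao [C] recently proved injectivity of $\iota$ for generalized conifolds, even before localization, and for $\mathbb C^3/(\mathbb Z_2\times\mathbb Z_2)$ after localization. These are the toric geometries without compact divisors. He also showed that injectivity fails for some non-toric orbifolds. Neguţ [N2] determined the image of the localized $K$-theoretic Hall algebra for a class of tilings containing the geometrically consistent ones, but not the kernel. To my knowledge, Theorem A(1) and the generation statement in A(2) were open in the presence of compact divisors.

The vanishing in Theorem B was conjectured by Beaujard–Manschot–Pioline [BMP] and Mozgovoy–Pioline [MP]. It was proved for local $\mathbb P^2$ in [BDLP]. The preprint [dP] treats quiver models of the local toric del Pezzo surfaces and local $\mathrm{PdP}_2$. Theorem B proves it for all toric diagrams and all consistent tilings.

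We do not address the finer conjectures on the values of $\Omega_*(d)$ when $\theta_d=0$ [MP, De], nor injectivity before localization.

### 1.4. Method

We recall an idea used by Neguţ in [N1], following Zhao [Z]. A Hall algebra class restricts to zero on any invariant locus where $\operatorname{tr}W\neq0$, so the equivariant cohomology of that locus constrains the image of $\iota$.

Similarly, the CoHA is defined relative to the whole locus $U=\{\operatorname{Re}\operatorname{tr}W>0\}$, whose cohomology controls the kernel of $\iota$ as well as its image. In place of individual wheels we use the full fixed loci of subtori. These are representation spaces of the universal cover of $Q$, and we analyse them by applying Theorem B to large finite covers.

## 2. Preliminaries

In this section $(Q,W)$ is any finite quiver with a *quasi-homogeneous* potential. This means that $W$ is homogeneous of positive degree for some positive integer weights on the arrows. Consistent tilings qualify, because (1) has a positive rational solution.

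Let $X_d$ be the representation space, $G_d=\prod GL_{d_i}$, and $f=\operatorname{tr}W$. The critical points of $f$ are the $J$-modules. The weights define a $\mathbb C^*$-action contracting both $X_d$ and $\mathcal M_d=X_d/\!/G_d$ to a point $0$.

Let $S_i$ be the one-dimensional module at $i$ on which all arrows vanish. A module is *nilpotent* if its composition factors are among the $S_i$. Equivalently, it maps to $0\in\mathcal M_d$.

### 2.1. Stability

Semistability in dimension $d$ depends only on the signs of $\theta(e)$ for $0\le e\le d$. So $\theta$ may be taken rational when needed, and we have:

**(S1)** If $\theta\in d^\perp$ is close enough to $\theta'\in d^\perp$, every $\theta$-semistable module of dimension $d$ is $\theta'$-semistable.

The moduli space of $\theta$-semistable $J$-modules is projective over $\mathcal M_d$ [K]. Its image is closed and $\mathbb C^*$-invariant, so contains $0$ if it is nonempty. Hence:

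**(S2)** If a $\theta$-semistable $J$-module of dimension $d$ exists, then a nilpotent one exists.

### 2.2. The Hall algebra

For a space $A$ with a group action and an invariant function $f$, write $\mathcal H(A)$ for the equivariant cohomology of the pair $(A,\{\operatorname{Re}f>0\})$. Put $U_d=\{\operatorname{Re}f>0\}\subset X_d$ and
$$\mathcal H_d=\mathcal H(X_d)=H_{G_d\times T}(X_d,U_d).$$
By homogeneity this is the rapid decay cohomology of [KS].

It is also the critical cohomology. Indeed, the vanishing cycle functor, normalized to preserve perverse sheaves, is
$$\phi_f=\big(R\Gamma_{\{\operatorname{Re}f\le0\}}(-)\big)\big|_{f^{-1}(0)}$$
(see [KaS]), and by contraction both theories are computed by the equivariant stalk of $\phi_f\mathbb Q$ at $0$.

For $\tau=(d_1,\dots,d_r)$ with sum $d$, let $X_\tau\subset X_d$ and $P_\tau\subset G_d$ consist of the elements preserving a fixed flag of type $\tau$. The Hall product is the composite
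$$\bigotimes_j\mathcal H(X_{d_j})\to\mathcal H\Big(\prod_jX_{d_j}\Big)\cong\mathcal H(G_d\times_{P_\tau}X_\tau)\xrightarrow{\pi_{\tau*}}\mathcal H(X_d).$$
Here the first map is the external product, with the sum of the functions on the product space, and $\pi_\tau$ is the natural proper map. Forgetting the open subsets gives the homomorphism $\iota$ to the CoHA with zero potential, which is $\mathcal V$ [KS, §2]. It lies in the long exact sequence
$$\cdots\to\mathcal H_d\xrightarrow{\iota}\mathcal V_d\to H_{G_d\times T}(U_d)\to\cdots.$$

**Lemma 2.1 (Thom–Sebastiani).** *Let $T$ be trivial, and let $A_j\subset X_{d_j}$ be open and invariant under $G_{d_j}\times\mathbb C^*$. Then the external product $\bigotimes\mathcal H(A_j)\to\mathcal H(\prod A_j)$ is an isomorphism.*

*Proof.* By induction consider two factors $A,B$, on which $\operatorname{Re}f$ equals $u,v$. By Künneth it suffices to show that the inclusion $\{u+v>0\}\subset\{u>0\}\cup\{v>0\}$ is a cohomology isomorphism.

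Homogeneity gives $\{u>0\}\cong\{u=1\}_A\times\mathbb R_{>0}\times B$. Over this set the inclusion replaces each fibre $\mathbb R_{>0}$ by the interval $u>\max(0,-v)$, so it is a homotopy equivalence. The same holds over $\{v>0\}$. Over the intersection the inclusion is an equality. Apply Mayer–Vietoris. ∎

Finally, let $\mathcal F_d$ be the smooth variety of pairs consisting of a representation and a complete flag $F_\bullet$ of $Q_0$-graded subspaces such that every arrow sends $F_j$ into $F_{j-1}$. The map $\mathcal F_d\to X_d$ is proper and $f$ vanishes on its image. Pushforward therefore gives
$$\sigma:H_{G_d\times T}(\mathcal F_d)\to\mathcal H_d .$$
If $Q$ has no loops, the image of $\sigma$ is the span of the products of elements of the $\mathcal H_{e_i}$.

## 3. Proof of Theorem B

Let $(Q,W)$ be a consistent tiling and $\delta=(1,\dots,1)$. Incoming and outgoing arrows alternate around each vertex $i$; let $n_i$ be the number of each. In particular $\theta_d(\delta)=0$.

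Let $\Pi$ be the polytope of functions $r:Q_1\to\mathbb R_{\ge0}$ with sum 1 on each face. Its integer points are the *perfect matchings*, which we also regard as sets of arrows. Since the dual graph is bipartite, $\Pi$ is their convex hull. For $r\in\Pi$ define
$$k_r(d)=\sum_i(n_i-1)d_i-\sum_ar_a\,(d_{s(a)}+d_{t(a)}).$$
By (1), $k_{R/2}=0$. Since $\sum_ar_a$ is constant on $\Pi$, it follows that $k_r(\delta)=0$ for all $r\in\Pi$.

Let $D$ be a perfect matching. Let $x:Q_1\to\mathbb C^*$ be a *cocycle*, meaning that its product around each face is 1. Define a $J$-module $N_{D,x}$ of dimension $\delta$ by letting $a$ act as $0$ if $a\in D$ and as $x_a$ otherwise. The relation between these modules and stability goes back to [IU].

**Lemma 3.1.** *Let $M$ be a nilpotent $J$-module with $k_D(\dim M)<0$. Then for every cocycle $x$ there is a nonzero homomorphism $M\to N_{D,x}$ or $N_{D,x}\to M$.*

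*Proof.* For $J$-modules $M,N$, consider the standard complex $C(M,N)$ in degrees $0,\dots,3$:
$$\bigoplus_i\operatorname{Hom}(M_i,N_i)\to\bigoplus_a\operatorname{Hom}(M_{s(a)},N_{t(a)})\to\bigoplus_b\operatorname{Hom}(M_{t(b)},N_{s(b)})\to\bigoplus_i\operatorname{Hom}(M_i,N_i).$$
Its differentials are
$$g\mapsto(N_ag_{s(a)}-g_{t(a)}M_a)_a,\qquad \xi\mapsto(\xi(\partial_bW))_b,\qquad \eta\mapsto\Big(\sum_{t(b)=i}N_b\eta_b-\sum_{s(b)=i}\eta_bM_b\Big)_i,$$
where
$$\xi(a_m\cdots a_1)=\sum_jN_{a_m}\cdots N_{a_{j+1}}\,\xi_{a_j}\,M_{a_{j-1}}\cdots M_{a_1}.$$
It is a complex because of the relations and the identity $\sum_a[a,\partial_aW]=0$. It is an exact functor of $M$. We have $H^0=\operatorname{Hom}_J(M,N)$, and for finite-dimensional $N$ the trace pairing gives $H^3=\operatorname{Hom}_J(N,M)^*$.

Let $\mathcal O=\mathbb C[[y]]$. Define $\widehat N$ by $\widehat N_i=\mathcal O$ and $\widehat N_a=x_ay^{D_a}$. Every face acts as $y$, so $\widehat N$ is a $J$-module, and $\widehat N/y\widehat N=N_{D,x}$. We claim that $C(M,\widehat N)$ has cohomology of finite length, and that
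$$\sum_j(-1)^j\operatorname{length}H^j\big(C(M,\widehat N)\big)=k_D(\dim M). \tag{2}$$

By additivity we may take $M=S_i$. The complex is then $\mathcal O\to\mathcal O^{n_i}\to\mathcal O^{n_i}\to\mathcal O$. Its middle terms are indexed by the arrows $a$ leaving $i$ and the arrows $b$ entering $i$. Rescale the standard basis vectors in the four degrees by
$$1,\qquad \widehat N_a,\qquad y/\widehat N_b,\qquad y .$$
The rescaled vectors span a subcomplex $C'$ with differentials
$$1\mapsto(1,\dots,1),\qquad (u_a)\mapsto(u_{a^+(b)}-u_{a^-(b)})_b,\qquad (v_b)\mapsto\sum_bv_b .$$
Here $a^\pm(b)$ is the arrow following $b$ in its positive or negative face. Since the link of $i$ is a circle, $C'$ is the cochain complex of an $n_i$-gon augmented at both ends, and so is exact. The terms of the quotient by $C'$ have lengths
$$0,\qquad\sum_{s(a)=i}D_a,\qquad\sum_{t(b)=i}(1-D_b),\qquad1 .$$
Their alternating sum is $k_D(e_i)$. This proves (2).

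Suppose both Hom spaces in the lemma vanish. By the long exact sequence for multiplication by $y$, this multiplication is injective on $H^1(C(M,\widehat N))$ and surjective on $H^3(C(M,\widehat N))$. Both groups have finite length, so both vanish. Then (2) gives $k_D(\dim M)\ge0$, a contradiction. ∎

**Lemma 3.2.** *Suppose $\theta_d\ne0$. For every $\theta'\in\delta^\perp$ close enough to $\theta_d$, there is a perfect matching $D$ such that $k_D(d)<0$ and all $N_{D,x}$ are $\theta'$-semistable.*

*Proof.* Put $w^d_a=d_{s(a)}+d_{t(a)}$, and for $\lambda\in\mathbb R^{Q_0}$ put $(\nabla\lambda)_a=\lambda_{t(a)}-\lambda_{s(a)}$. Since in-degrees equal out-degrees,
$$\langle w^d,\nabla\lambda\rangle=\theta_d(\lambda). \tag{3}$$
Choose $\lambda$ with $\theta_d(\lambda)>0$. For small $\epsilon>0$, the point $r=R/2+\epsilon\nabla\lambda$ lies in $\Pi$ and has $k_r(d)=-\epsilon\theta_d(\lambda)<0$. Hence $k_D(d)<0$ for every matching $D$ maximizing $\langle w^d,D\rangle$.

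The kernel of $\nabla$ is $\mathbb R\delta$, so we can write $\theta'=\langle w,\nabla(-)\rangle$ with $w$ close to $w^d$. Let $D$ maximize $\langle w,D\rangle$. There are finitely many matchings, so $D$ also maximizes $\langle w^d,D\rangle$.

If $I\subset Q_0$ supports a submodule of $N_{D,x}$, then every arrow leaving $I$ lies in $D$. Thus $D+\nabla1_I$ is again a perfect matching. Maximality gives $\theta'(1_I)=\langle w,\nabla1_I\rangle\le0$. ∎

**Lemma 3.3.** *Let $L$ be an indecomposable nilpotent submodule or quotient of $N_{D,x}$, of dimension $e\neq\delta$. If $L$ is $\theta_e$-semistable, then $L=S_i$ for a vertex $i$ without loops.*

*Proof.* Write $e=1_I$. Let $E$ be the set of arrows with both ends in $I$. Let $E^\pm\subset E$ consist of the arrows whose positive, respectively negative, face has a vertex outside $I$.

No arrow $a\in E^\pm$ lies in $D$. If it did, the rest of its face would be a path from $t(a)$ to $s(a)$ acting invertibly in $N_{D,x}$. Such a path has all its vertices in $I$: follow it forwards from $t(a)$ if $L$ is a submodule, and backwards from $s(a)$ if $L$ is a quotient. So the arrows of $E^\pm$ act nontrivially on $L$.

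For a submodule of $L$ of dimension $e'$, we have
$$\theta_e(e')=\sum_{a\in E}(e'_{t(a)}-e'_{s(a)})=\sum_{a\in E^+}(e'_{t(a)}-e'_{s(a)}),$$
because $E\setminus E^+$ is a disjoint union of face cycles. Every term of the last sum is nonnegative.

Suppose $a\in E^+$, and take the submodule generated by $L_{t(a)}$. By nilpotency it does not contain $L_{s(a)}$. Then $\theta_e(e')>0$, contrary to semistability. Hence $E^+=\emptyset$, and likewise $E^-=\emptyset$.

Thus a face containing an arrow of $E$ has all its arrows in $E$. The dual graph is connected and $I\ne Q_0$, so $E=\emptyset$. Since $L$ is indecomposable, the lemma follows. ∎

**Lemma 3.4.** *Suppose all arrows leaving $i$ lie in $D$, so that $S_i\subset N_{D,x}$. Then $S_i$ is not a quotient of $N_{D,x}$, and the modules $K_x=N_{D,x}/S_i$ fall into infinitely many isomorphism classes. The dual statement holds if all arrows entering $i$ lie in $D$.*

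*Proof.* Each face has exactly one arrow in $D$. So no arrow entering $i$ lies in $D$, and each face passes through $i$ at most once. This gives the first claim.

Suppose $K_x\cong K_{x'}$. After changing $u=x/x'$ by a coboundary, we have $u=1$ on all arrows outside $D$ that do not meet $i$. A face entering $i$ by $b$ and leaving by $a$ then gives $u_au_b=1$. Going around $i$, we find that $u$ equals a constant $c$ on the incoming arrows and $c^{-1}$ on the outgoing ones.

A coboundary supported at $i$ makes $c=1$. Now $u=1$ outside $D$, and hence everywhere by the face relations. So $x$ and $x'$ have the same class in $H^1(\mathbb T,\mathbb C^*)=(\mathbb C^*)^2$, which is infinite. The dual statement follows by reversing arrows. ∎

*Proof of Theorem B.* Let $P=\mathbb Rd+\mathbb R\delta$, on which $\theta_d$ vanishes. Choose $\theta'\in P^\perp$ arbitrarily close to $\theta_d$ and vanishing on no integer vector outside $P$. We take it close enough that Lemma 3.2 applies, giving a matching $D$, and that
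$$\theta_d(e)>0\ \Longrightarrow\ \theta'(e)>0\qquad\text{for integer vectors }0\le e\le d. \tag{4}$$

If there is no $\theta'$-semistable $J$-module of dimension $d$, we are done by (S1). Otherwise there is a nilpotent one, by (S2). Since $k_D(d)<0$, one of its $\theta'$-stable factors $L$ has dimension $e$ with $k_D(e)<0$.

Write $e=\alpha d+\beta\delta$. Since $k_D(\delta)=0$, we have $\alpha>0$ and $e\ne\delta$. Also $\theta_e=\alpha\theta_d$, so $L$ is $\theta_e$-semistable by (4).

By Lemma 3.1 there is a nonzero map between the $\theta'$-stable module $L$ and the $\theta'$-semistable module $N_{D,1}$. So $L$ is a submodule or quotient of $N_{D,1}$. By Lemma 3.3, $L=S_i$ for a vertex without loops. Therefore
$$d=me_i+b\delta,\qquad m>0,\quad b\ge0 .$$
If $b=0$, the first alternative of the theorem holds.

Let $b>0$, and suppose first that $S_i$ is a submodule of $N_{D,1}$. The only vectors in $P$ with entries in $\{0,1\}$ are $0$, $e_i$, $\delta-e_i$ and $\delta$. Hence the $\theta'$-stable factors of $N_{D,x}$ are $S_i$ and $K_x$.

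Let $M$ be any nilpotent $\theta'$-semistable $J$-module of dimension $d$. By Lemma 3.4, we can choose $x$ such that $K_x$ is not a stable factor of $M$. Lemma 3.1 gives a nonzero map between $M$ and $N_{D,x}$. Its image has only stable factors common to both modules, so it is $S_i$. Since $S_i$ is not a quotient of $N_{D,x}$, it is a quotient of $M$.

Now take $\theta\in d^\perp$ close to $\theta'$ with $\theta(e_i)<0$. Such $\theta$ form a nonempty open set, because $\theta'(e_i)=0$ and $d\notin\mathbb Re_i$. No module with quotient $S_i$ is $\theta$-semistable. By (S1) and (S2), there is no $\theta$-semistable $J$-module of dimension $d$.

If instead $S_i$ is a quotient of $N_{D,1}$, the dual argument shows $S_i\subset M$ for every such $M$, and we take $\theta(e_i)>0$. This proves the dichotomy.

For the last assertion, write $d=md_0$ with $d_0$ primitive. If $d_0=e_i$, then $i$ has no loops. The invariants are then those of a single vertex without arrows, and vanish for $m>1$.

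Otherwise apply the dichotomy to $m!\,d_0$. Taking direct sums shows that, for suitable generic $\theta$ arbitrarily near $\theta_d$, there are no semistable $J$-modules of dimension $jd_0$ for any $1\le j\le m$. The invariant $\Omega_*(d)$ is obtained by a plethystic logarithm from the virtual classes of these empty stacks, so it is zero. ∎

## 4. The universal cover

Let $\widetilde Q$ be the lift of a consistent tiling to the plane. A *zigzag path* is a doubly infinite path whose consecutive pairs of arrows lie alternately in positive and negative faces. Consistency implies that no zigzag path in $\widetilde Q$ repeats an arrow [Bo]. In particular, each one leaves every bounded set.

**Lemma 4.1.** *If $d\ne0$ is a finitely supported dimension vector on $\widetilde Q$, then $\theta_d(e_v)\neq0$ for some vertex $v$ of $\widetilde Q$.*

*Proof.* Suppose not. Orient the dual edges from negative to positive faces. By (3), $w^d$ is a closed 1-cochain on the dual cell decomposition of the plane. It is therefore exact, so there is a function $\alpha$ on faces with
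$$d_{s(a)}+d_{t(a)}=\alpha(F_a^+)+\alpha(F_a^-), \tag{5}$$
where $F_a^\pm$ are the two faces containing $a$. Since $w^d$ has finite support and the complement of a large disc is connected, we can normalize $\alpha$ to vanish outside a bounded set.

To the corner of a face $F$ at a vertex $v$, assign the number
$$c(v,F)=\operatorname{sign}(F)\,(d_v-\alpha(F)).$$
Equation (5) says that $c(s(a),F_a^\pm)=c(t(a),F_a^\mp)$. So $c$ is constant on the corners along each zigzag path. Every corner lies on such a path, and $c$ vanishes far away. Hence $c=0$.

Thus $d$ is constant on the vertices of each face. It is therefore constant, and so zero. ∎

Consider the following property of a finite quiver with potential.

**(∗)** There are no loops, and for every dimension vector $d$ supported on at least two vertices there is $\theta\in d^\perp$ for which no $J$-module of dimension $d$ is $\theta$-semistable.

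**Proposition 4.2.** *Every finite full subquiver of a disjoint union of copies of $\widetilde Q$, with the restricted potential, satisfies (∗).*

*Proof.* If the support of $d$ meets two copies, every module of dimension $d$ splits as a sum of modules of fixed dimensions $d',d''$ with disjoint supports. Take $\theta(d')=-\theta(d'')>0$.

Now let $d$ be supported in one copy. The finite cover $\widetilde Q/N\mathbb Z^2$ of $Q$ is a consistent tiling. For large $N$, the projection embeds a large neighbourhood of the support of $d$ as a full subquiver. It identifies the representation spaces of dimension $d$ and their potentials.

By Lemma 4.1, $\theta_d\ne0$ on this cover, so Theorem B gives the required $\theta$. For $d=e_v$ the module $S_v$ is always semistable, so Theorem B shows that $v$ has no loops. ∎

## 5. A criterion without torus action

**Theorem C.** *Let $(Q,W)$ be a finite quiver with quasi-homogeneous potential satisfying (∗), and let $T$ be trivial. Then $\sigma$ is surjective and $\iota$ is injective in every dimension.*

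The CoHA is then isomorphic to the subalgebra of $\mathcal V$ generated by the $\mathcal V_{e_i}$. Such an isomorphism was conjectured for nondegenerate potentials in [GGL], and fails for the Markov quiver [D2]. The proof uses approximation by proper maps, as in [DM], and the stratification method of [AB].

### Step 1: finite-dimensional approximation

Fix a rational $\theta\in d^\perp$, with semistable locus $X_d^{ss}\subset X_d$. Consider pairs consisting of $M\in X_d^{ss}$ and linear maps $\mathbb C^m\to M_i$, $i\in Q_0$, whose images lie in no proper subrepresentation $M'$ with $\theta(M')=0$. The group $G_d$ acts freely on these pairs. The quotient $Y$ is smooth, and the natural map $p:Y\to\mathcal M_d$ is projective [ER].

The codimension of the excluded pairs tends to infinity with $m$. So in any fixed degree and for large $m$, the map $\mathcal H(X_d^{ss})\to H_{G_d}(X_d^{ss})$ is identified with $\mathcal H(Y)\to H(Y)$.

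Let $\mathcal E=Rp_*\mathbb Q_Y$, and let $o$ be the inclusion of $0$ in $\mathcal M_d$. The function $f$ descends to $\mathcal M_d$. By the contracting action, the maps
$$H(Y,Y\setminus p^{-1}(0))\to\mathcal H(Y)\to H(Y)$$
are obtained by taking cohomology of the natural maps
$$o^!\mathcal E\to o^*\phi_f\mathcal E\to o^*\mathcal E. \tag{6}$$
Since $p$ is proper, $\phi_f\mathcal E=Rp_*\phi_f\mathbb Q_Y$. This complex is supported on the image of the semistable $J$-modules. In particular,
$$\mathcal H(X_d^{ss})=0\quad\text{if no $J$-module of dimension $d$ is $\theta$-semistable.} \tag{7}$$

### Step 2: surjectivity of $\sigma$

Fix $\theta$, and stratify each $X_d$ by Harder–Narasimhan type for the slope $\theta(e)/\sum_ie_i$ [R]. The stratum of type $\tau=(d_1,\dots,d_r)$ is the smooth variety
$$\mathsf S_\tau\cong G_d\times_{P_\tau}X_\tau^{ss},$$
where $X_\tau^{ss}$ is open in $X_\tau$ and is a vector bundle over $\prod X_{d_j}^{ss}$. The trace of $W$ depends only on the diagonal blocks. So Lemma 2.1 gives
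$$\mathcal H(\mathsf S_\tau)\cong\bigotimes_j\mathcal H(X_{d_j}^{ss}). \tag{8}$$

Order the nonempty strata so that all initial unions are open. Let $O$ be the initial union ending with $\mathsf S_\tau$. There is a long exact Gysin sequence
$$\cdots\to\mathcal H(\mathsf S_\tau)\to\mathcal H(O)\to\mathcal H(O\setminus\mathsf S_\tau)\to\cdots. \tag{9}$$
The first map, followed by restriction to $\mathsf S_\tau$, is multiplication by the Euler class of the normal bundle.

A central one-parameter subgroup of $\prod G_{d_j}$ acts trivially on $\prod X^{ss}_{d_j}$, and with nonzero weights on the normal bundle. Thus (8) is a module of polynomials in the equivariant parameter of this subgroup. The Euler class is a polynomial in that parameter whose leading coefficient is a nonzero rational number, so multiplication by it is injective.

Hence (9) breaks into short exact sequences. In particular, the restriction $\mathcal H_e\to\mathcal H(X_e^{ss})$ is surjective for every $e$.

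Next, the map $\pi_\tau^{-1}(O)\to O$ is just the closed embedding $\mathsf S_\tau\subset O$. Indeed, $G_d\times_{P_\tau}X_\tau^{ss}$ is dense in the irreducible variety $\pi_\tau^{-1}(O)$. It is also closed there, because it is proper over $O$.

It follows that a Hall product $x_1*\cdots*x_r$, with $x_j\in\mathcal H_{d_j}$, restricts on $O$ to the Gysin image of $\bigotimes_j x_j|_{X_{d_j}^{ss}}$. By (8) and the surjectivity just proved, these restrictions span the kernel of $\mathcal H(O)\to\mathcal H(O\setminus\mathsf S_\tau)$. Working through the strata in order, we conclude that every class in the kernel of $\mathcal H_d\to\mathcal H(X_d^{ss})$ is a sum of products of classes of smaller dimension.

If $d$ is supported on at least two vertices, choose $\theta$ by (∗). By (7), this kernel is all of $\mathcal H_d$. If $d=me_i$, then $X_d$ is a point and $\sigma$ is equivariant integration over a flag variety, which is surjective. By induction on $d$, the $\mathcal H_{e_i}$ generate $\mathcal H$. So $\sigma$ is surjective.

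### Step 3: injectivity of $\iota$

A simple $J$-module of dimension $d$ is semistable for every $\theta\in d^\perp$. By (∗), the only finite-dimensional simple $J$-modules are therefore the $S_i$. So every finite-dimensional $J$-module is nilpotent.

Fix a degree $k$, and apply Step 1 with $\theta=0$ and $m$ large. Then $\phi_f\mathcal E$ is supported at $0$. The map $\sigma$ factors through cohomology with supports in the nilpotent locus. By Step 2, the first map of (6) is therefore surjective in degree $k$.

By the decomposition theorem [BBD], $\mathcal E$ is a direct sum of complexes $\mathcal P[-n]$ with $\mathcal P$ a simple perverse sheaf. The sequence (6) splits accordingly. Each $\phi_f\mathcal P$ is perverse and supported at $0$, so its stalk lies in degree zero. Hence only summands with $n=k$ contribute to $\mathcal H_d^k$.

If such a $\mathcal P$ is not the skyscraper $\mathbb Q_0$, then $H^0(o^!\mathcal P)=\operatorname{Hom}(\mathbb Q_0,\mathcal P)=0$. By surjectivity, $\mathcal P$ contributes nothing to $\mathcal H_d^k$. On skyscraper summands, the second map of (6) is an isomorphism. So $\iota$ is injective in degree $k$. ∎

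## 6. Proof of Theorem A(1) and A(2)

We first show that $\sigma$ is surjective and $\iota$ is injective after tensoring with $\mathbb K$.

Let $T_d\subset G_d$ be the diagonal torus. By Leray–Hirsch, replacing $G_d$ by $T_d$ is a faithfully flat base change of all the groups and maps involved. We may therefore work equivariantly for $T_d\times T$. It suffices to prove both statements after localizing at each prime $\mathfrak p\subset H_{T_d\times T}(\mathrm{pt})$ with $\mathfrak p\cap H_T(\mathrm{pt})=0$.

The characters lying in $\mathfrak p$ form a saturated sublattice. Let $A\subset T_d\times T$ be the subtorus on which they are trivial. The condition on $\mathfrak p$ implies that $X^*(T)\to X^*(A)$ is injective.

**The fixed locus.** A matrix entry of an arrow $a:i\to j$ has weight $z_{j,r'}-z_{i,r}-h_a$. Decompose the space at each vertex into $A$-weight spaces. This identifies $X_d^A$ with a representation space of the quiver with vertices $Q_0\times X^*(A)$ and arrows
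$$(s(a),\lambda)\to(t(a),\lambda+h_a).$$
Since $H_1(\mathbb T,\mathbb Z)\to X^*(A)$ is injective, this quiver is a disjoint union of copies of $\widetilde Q$.

The restriction of $f$ is the trace of the lifted potential. The fixed locus $\mathcal F_d^A$ is the variety $\mathcal F$ of this quiver, and $T_d$ is a maximal torus of its gauge group.

**Comparison.** Pushforward gives a commutative diagram in $(T_d\times T)$-equivariant cohomology:
$$\begin{array}{ccccc}
H(\mathcal F_d^A)&\xrightarrow{\ \sigma^A\ }&H(X_d^A,U_d^A)&\xrightarrow{\ \iota^A\ }&H(X_d^A)\\
\downarrow&&\downarrow&&\downarrow\\
H(\mathcal F_d)&\xrightarrow{\ \sigma\ }&H(X_d,U_d)&\xrightarrow{\ \iota\ }&H(X_d).
\end{array}$$

The vertical maps become isomorphisms at $\mathfrak p$. Indeed, the third terms of their Gysin sequences are modules over the rings $H(\mathcal F_d\setminus\mathcal F_d^A)$ or $H(X_d\setminus X_d^A)$. By the localization theorem, each of these rings is annihilated by a product of characters that are nontrivial on $A$. Such a product is not in $\mathfrak p$.

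Choose a subtorus $A'\subset A$ mapping isogenously onto $T$. Then $T_d\times A'\to T_d\times T$ is an isogeny, and $A'$ acts trivially on the fixed loci. So the top row is its $T_d$-equivariant version tensored over $\mathbb Q$ with $H_{A'}(\mathrm{pt})$.

By Proposition 4.2, Theorem C and Leray–Hirsch, $\sigma^A$ is surjective and $\iota^A$ is injective. The same therefore holds for $\sigma$ and $\iota$ at $\mathfrak p$. This proves (1), and shows that $\iota$ and $\iota\sigma$ have the same image over $\mathbb K$.

**The image.** Inside the space of representations with an invariant complete flag, $\mathcal F_d$ is cut out by the diagonal entries of the loops. So the image of $\iota\sigma$ is spanned by shuffle products of the elements
$$z_{i,1}^m\prod_{a\text{ a loop at }i}(-h_a),\qquad i\in Q_0,\ m\ge0.$$
Since $\widetilde Q$ has no loops, each loop of $Q$ is nontrivial in $H_1(\mathbb T,\mathbb Z)$, so its weight $h_a$ is nonzero. The image over $\mathbb K$ is therefore $\mathcal Y^+$. This proves (2). ∎

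## 7. Proof of Theorem A(3)

We use the following case of Neguţ's theorem [N2]. It is stated there for "shrubby" quivers, which are shown to include the geometrically consistent ones.

> Let $t_a$ be positive real numbers with product 1 around each face, inducing an injection $H_1(\mathbb T,\mathbb Z)\to\mathbb R_{>0}$. Consider the shuffle algebra of symmetric complex Laurent polynomials with kernel $\prod_{a:i\to j}(1-t_ax/x')\big/(1-x/x')^{\delta_{ij}}$. The subalgebra generated by the one-variable Laurent polynomials consists exactly of the elements vanishing on the wheels $x^{(j)}=t_{a_j}x^{(j-1)}$ of all faces.

We transfer this to the additive setting. Embed $\mathbb K$ in $\mathbb R$ and extend scalars to $\mathbb C$. Let $\mathfrak S_d=\prod_i\mathfrak S_{d_i}$. We must compare two ideals of functions on $\mathbb C^{|d|}/\mathfrak S_d$.

The first is the radical ideal of the union of the wheels. The second is $\mathcal Y_d^+$. It is the sum, over all orderings $(i_1,\dots,i_{|d|})$ of the colours, of the images of the maps
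$$g\longmapsto\operatorname{Sym}\Big(g\prod_{r<s}\zeta_{i_ri_s}(z_r,z_s)\Big),\qquad g\in\mathbb C[z_1,\dots,z_{|d|}].$$
These are maps of finite modules over the symmetric polynomials. The associated analytic ideal sheaf thus has the same description with $g$ holomorphic. Both descriptions apply equally in the multiplicative setting.

Fix a polydisc $B=\{|z_r|<\rho\}$. For small $\epsilon>0$, put $x=e^{\epsilon z}$ and $t_a=e^{\epsilon h_a}$. These $t_a$ satisfy the hypotheses of the quoted theorem. The substitution identifies $B/\mathfrak S_d$ with an open subset of $(\mathbb C^*)^{|d|}/\mathfrak S_d$, and matches the two wheel loci.

The two kernels differ by a holomorphic unit on $B$, because $(1-e^{-\epsilon u})/u$ is a unit for bounded $u$ and small $\epsilon$. This unit can be absorbed into $g$. By the quoted theorem, our two ideals have the same analytic ideal sheaf on $B/\mathfrak S_d$. Since $\rho$ is arbitrary and analytification is faithfully flat, the ideals are equal. ∎
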